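\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\E{\mathbb E}
\def\Z{\mathbb Z}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\tmix{t_{\mathrm{mix}}}

\title{Polynomial mixing and perfect sampling for the low-temperature\\ Ising dynamics with plus boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Glauber dynamics for the Ising model with plus boundary conditions mixes in polynomial time at all sufficiently low temperatures, on every finite subset of $\Z^d$ and in every dimension $d\ge2$. The degree of the polynomial depends only on $d$. The best previous bounds known to us are quasi-polynomial for $d=2$ and stretched exponential in the volume for $d\ge3$. It follows that single-site coupling from the past is a polynomial-time perfect sampler for these models, and that the infinite-volume plus phase relaxes at least at a stretched exponential rate. The proof compares the dynamics with an Ising model on a helical lattice, whose interface can advance without nucleating a new layer. We control this interface with a hierarchy of polymer models.
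\end{abstract}

\section{Introduction}

At low temperature a spin system can have several competing phases, and a local Markov chain may need exponential time to pass from one to another. Polymer and contour models avoid this obstacle by describing a single phase as a dilute gas of defects. This idea led to the polynomial-time algorithms of Helmuth, Perkins and Regts~\cite{HPR}, to the polymer dynamics of~\cite{CGGPSV}, and to the near linear-time perfect sampler of Blanca, Cannon and Perkins~\cite{BCP}.

These algorithms only have to deal with configurations that already lie in the right phase. They leave open an older question. Once a boundary condition has selected a phase, does the ordinary single-site dynamics reach it in polynomial time from every initial configuration? The basic case is the Ising model in a box with plus boundary conditions, where polynomial mixing is a long-standing conjecture; see~\cite{MT,LMST}. We prove this conjecture at low temperatures in all dimensions.

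\subsection{Mixing with plus boundary conditions}

Let $\Lambda\subset\Z^d$ be finite. The Ising measure $\mu^+_\Lambda$ is supported on configurations $\sigma\in\{\pm1\}^{\Z^d}$ that equal $+1$ outside $\Lambda$. It gives $\sigma$ probability proportional to $e^{-2\beta B(\sigma)}$, where $B(\sigma)$ is the number of \emph{broken} bonds, that is, nearest-neighbor pairs with different spins. The measure $\mu_\Lambda^-$ is defined in the same way. In the Glauber dynamics each site of $\Lambda$, at rate one, resamples its spin from the conditional distribution given all other spins. The mixing time $\tmix$ is the first time at which the chain is within total variation distance $1/4$ of $\mu_\Lambda^+$ from every initial state.

\begin{theorem}\label{thm:main}
For every $d\ge2$ there are constants $\beta_0$ and $C$ such that the following holds. If $\beta\ge\beta_0$ and $\Lambda\subset\Z^d$ has $n$ sites, then the inverse spectral gap and the mixing time of the Glauber dynamics for $\mu^+_\Lambda$ are at most $e^{C\beta}n^C$.
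\end{theorem}

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|c|}
\hline
Reference & Dimension & Range of $\beta$ & Mixing time\\
\hline
Martinelli~\cite{Mar} & $2$ & large & $\exp(O(\ell^{1/2+\varepsilon}))$\\
Martinelli and Toninelli~\cite{MT} & $2$ & large & $\exp(O(\ell^{\varepsilon}))$\\
Lubetzky, Martinelli, Sly and Toninelli~\cite{LMST} & $2$ & $\beta>\beta_c$ & $\ell^{O(\log\ell)}$\\
Sugimine~\cite{Sug} & $3$ & large & $\exp(O(\ell\log^2\ell))$\\
Theorem~\ref{thm:main} & all $d\ge2$ & large & $\ell^{O(1)}$\\
\hline
\end{tabular}
\caption{Upper bounds for a box of side $\ell$ with plus boundary conditions.}
\label{tab}
\end{table}

Table~\ref{tab} compares the theorem with the best earlier bounds that we know of. Polynomial bounds were known at zero temperature~\cite{CMST,Lac}. At positive temperature, Gheissari and Sinclair~\cite{GS} showed that the dynamics equilibrates quickly within a phase when it starts from the corresponding ground state. The difficulty in Theorem~\ref{thm:main} is the all-minus start, from which an interface must cross the whole domain.

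We do not reach the critical temperature, as~\cite{LMST} does in the plane, and we do not obtain the predicted order $\ell^2$. The proof uses monotonicity, so it does not cover the Potts model.

\subsection{Applications to perfect sampling and to the plus phase}

The measure $\mu_\Lambda^+$ can be sampled in polynomial time through other representations of the model~\cite{JS93,GJ,HPR}. Theorem~\ref{thm:main} shows that the simplest perfect sampler is also efficient.

\begin{corollary}\label{cor:cftp}
In the setting of Theorem~\ref{thm:main}, monotone coupling from the past~\cite{PW} for the Glauber dynamics outputs an exact sample from $\mu_\Lambda^+$ after at most $e^{C'\beta}n^{C'}$ spin updates in expectation, where $C'$ depends only on $d$.
\end{corollary}

Let $\mu^+$ be the plus measure on $\Z^d$, and let $P_t$ be the semigroup of the dynamics on $\Z^d$. Huse and Fisher~\cite{HF} predicted that autocorrelations under $\mu^+$ decay like $e^{-c\sqrt t}$ for $d=2$, and faster for $d\ge3$. The quasi-polynomial bound of~\cite{LMST} gives a rate slower than every stretched exponential.

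\begin{corollary}\label{cor:decay}
For every $d\ge2$ there is $\alpha>0$ such that, for $\beta\ge\beta_0$ and all sufficiently large $t$,
\[
\operatorname{Var}_{\mu^+}(P_t\sigma_0)\le \exp(-t^\alpha).
\]
\end{corollary}

\subsection{A mobile interface}

The proof has three parts. First, if the spectral gap is small, then the slowest eigenfunction $f$ has a small Dirichlet form under many other Ising measures, including those with any other boundary condition. We may therefore choose a measure in which an interface is typical, and we never have to study very unlikely configurations.

Second, we choose a measure whose interface moves freely. For $d\ge3$ a flat interface does not, since it must nucleate each new layer. We wrap the lattice helically, so that the interface always carries a step, the step carries a kink, and so on down to a single line. Moving this line by one site is a symmetry of the model. We realize this move by single-site flips with polynomial congestion. Repeating it carries the minus phase to the plus phase while changing $f$ very little, which is a contradiction.

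Third, we bound the fluctuations of the interface at every level. We remove bubbles from the bulk, then walls from the interface, then walls from the step, and so on. At each level the objects removed form a polymer model.

Several ingredients are classical. The increasing eigenfunction appears in~\cite{Nacu}, and encoding a path by its complementary path is due to Jerrum and Sinclair~\cite{JS89}. Growth by steps and kinks is the standard picture of crystal growth~\cite{BCF}. The decomposition of an interface into walls is due to Dobrushin~\cite{Dob}. For cluster expansions of decorated interfaces and of steps, see~\cite{HKZ,DKS,BEF}.

Throughout, $c$ and $C$ denote positive constants that depend only on $d$ and may change from line to line. We take $\beta$ large in terms of $d$. We use standard monotonicity properties of the Ising model~\cite{FV} and standard facts about reversible chains~\cite{LP} without further comment.

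\section{Glauber dynamics: the spectral gap}\label{sec:gap}

In this section we derive Theorem~\ref{thm:main} from three lemmas, which are proved in Section~\ref{sec:paths}. The gap is the minimum of the gaps of the nearest-neighbor components of $\Lambda$. So we may assume that $\Lambda$ lies in a box $\Lambda_1$ of side $\ell=\max\{n,\ell_0\}$, where $\ell_0$ is a large constant depending only on $d$. Let $\Lambda_2$ be the concentric box of side $3\ell$, and set
\[
L=\ell^2,\qquad N=L^{d-1}.
\]

\subsection{The slowest eigenfunction}

Let $\cL$ be the generator of the dynamics and $\lambda$ its spectral gap. There is a nonzero increasing function $f$ with $\cL f=-\lambda f$. Indeed, increasing functions span all functions, so some increasing $g$ of mean zero has a nonzero projection onto this eigenspace. That projection is $\lim_{t\to\infty}e^{\lambda t}e^{t\cL}g$, which is increasing. We normalize $f$ so that $f(+)-f(-)=1$, where $\pm$ denote the constant configurations. Then $|f|\le1$.

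We view $f$ as a function of the spins on any set that contains $\Lambda$. Write $\nabla_vf\ge0$ for the change in $f$ when the spin at $v$ is switched from $-1$ to $+1$.

Let $\nu$ be an Ising measure on a finite graph of maximum degree at most $2d$ that contains $\Lambda$, with couplings $\pm\beta$ and possibly with some spins fixed. Let $p_v^\nu(\sigma)$ be the conditional probability of a plus at $v$ given the other spins, and let $p_v(\sigma)$ be the same quantity for $\mu_\Lambda^+$, computed from the spins in $\Lambda$. We call $\nu$ \emph{comparable} if $p_v^\nu\le p_v$ on the support of $\nu$ for all $v\in\Lambda$, or if $p_v^\nu\ge p_v$ there for all $v\in\Lambda$. For example, $\mu_U^-$ is comparable for every $U$, and $\mu_U^+$ is comparable if $U\supseteq\Lambda$ or $U\subseteq\Lambda$.

\begin{lemma}\label{lem:compare}
If $\nu$ is comparable, then $\nu(\nabla_vf)\le e^{C\beta}\sqrt\lambda$ for every site $v$ whose spin is not fixed.
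\end{lemma}

\begin{proof}
Let $\cL^\nu$ be the generator that resamples each site of $\Lambda$ according to $\nu$. Then
\[
\cL^\nu f=-\lambda f+\sum_{v\in\Lambda}(p_v^\nu-p_v)\nabla_vf .
\]
Hence $\cL^\nu f\le\lambda$ everywhere or $\cL^\nu f\ge-\lambda$ everywhere. Since $\nu(\cL^\nu f)=0$, in both cases $\nu(|\cL^\nu f|)\le2\lambda$. By reversibility,
\[
\sum_{v\in\Lambda}\nu\big(p_v^\nu(1-p_v^\nu)(\nabla_vf)^2\big)=-\nu(f\cL^\nu f)\le2\lambda .
\]
If the spin at $v\in\Lambda$ is not fixed, then $p_v^\nu(1-p_v^\nu)\ge e^{-C\beta}$, and the claim follows from the Cauchy--Schwarz inequality. For $v\notin\Lambda$ we have $\nabla_vf=0$.
\end{proof}

\subsection{The helical Ising model}

Let $G=[L]\times\Z_N$, where $[L]=\{1,\dots,L\}$. Its bonds join sites that differ by $(1,0)$ or by $(0,L^i)$ with $0\le i\le d-2$. A \emph{column} is a set of sites with the same first coordinate $x$. The graph $G$ is the quotient of the slab $[L]\times\Z^{d-1}$ under
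\[
(x,y_0,\dots,y_{d-2})\mapsto\Big(x,\sum\nolimits_i y_iL^i\Big).
\]
We measure distances in the quotient of the $\ell_\infty$ metric. From now on, sites are \emph{adjacent} if they are at distance one, and connectivity refers to this adjacency. Distinct points of the slab with the same image are at distance at least $L$, so boxes of side at most $L/2$ embed in $G$.

A configuration is a function $\sigma:[L]\times\Z_{2N}\to\{\pm1\}$ with $\sigma(x,y+N)=-\sigma(x,y)$. A bond of $G$ is broken if its lifts to $[L]\times\Z_{2N}$ are broken. Let $\mu(\sigma)\propto e^{-2\beta B(\sigma)}$, where $B$ counts the broken bonds of $G$. This is an Ising measure on $G$ with one seam of negative couplings. It is invariant under the shift $(\tau\sigma)(x,y)=\sigma(x,y-1)$, and $\tau^N\sigma=-\sigma$. We embed $\Lambda_2$ and its outer boundary as a box in $[L]\times\Z_{2N}$. Then $\mu$ is comparable.

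As a warm-up, consider zero temperature. The ground states are the configurations $g_h$, $h\in\Z_{2N}$, where $g_h(y)=+1$ exactly when $h\le y<h+N$. The states $g_h$ and $g_{h+1}$ differ at one site of $G$ in each column. Flipping these sites from left to right never breaks more than one extra bond. After $N$ such sweeps every spin has been reversed. The next lemmas give the version of this that we need at positive temperature. Set
\[
\delta=L^{-2d}+e^{C\beta}L^C\sqrt\lambda
\]
with $C$ sufficiently large.

\begin{lemma}\label{lem:phase}
Let $U\subseteq\Lambda_2$, and suppose that $\nu\in\{\mu_U^+,\mu_U^-\}$ is comparable. Then $\nu(|f-\nu(f)|)\le\delta$.
\end{lemma}

\begin{lemma}\label{lem:shift}
If $\sigma\sim\mu$, then $\E|f(\sigma)-f(\tau\sigma)|\le3\delta$.
\end{lemma}

\begin{lemma}\label{lem:surface}
Let $\cA$ be the event that there is a set $U$ with $\Lambda_1\subseteq U\subseteq\Lambda_2$ such that every site outside $U$ joined to $U$ by a bond has spin $+1$. Then $\mu(\cA)\ge1/3$.
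\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Remove the sites of $\Lambda_2$ one at a time, starting with those outside $\Lambda$. For every set $U$ in this sequence, both $\mu_U^+$ and $\mu_U^-$ are comparable. The measure $\mu^\pm_{U\setminus\{v\}}$ is $\mu_U^\pm$ conditioned on an event of probability at least $1/2$. By Lemma~\ref{lem:phase}, each removal changes the mean of $f$ by at most $2\delta$. Hence
\[
\mu^+_{\Lambda_2}(f)-\mu^-_{\Lambda_2}(f)\ge1-4L^d\delta .
\]

The sets $U$ in the definition of $\cA$ are closed under unions, and the event that $U$ is the largest one depends only on spins outside $U$. Given this event, the spins in $U$ have law $\mu_U^+$, which dominates $\mu^+_{\Lambda_2}$. The function $f(\sigma)-f(-\sigma)$ is increasing, so
\[
\E[f(\sigma)-f(-\sigma)\mid\cA]\ge1-4L^d\delta\qquad(\sigma\sim\mu).
\]
On the other hand, $N$ applications of Lemma~\ref{lem:shift} give $\E|f(\sigma)-f(-\sigma)|\le3N\delta$. By Lemma~\ref{lem:surface}, $1-4L^d\delta\le9N\delta$, so $\delta\ge L^{-d}/13$. The definition of $\delta$ now gives $\lambda\ge e^{-C\beta}L^{-C}$.

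Finally, every configuration has probability at least $e^{-C\beta n}$ under $\mu_\Lambda^+$, so $\tmix\le C\beta n/\lambda$.
\end{proof}

\section{Paths between typical configurations}\label{sec:paths}

We prove Lemmas~\ref{lem:phase} and~\ref{lem:shift} by turning one sample into another, one cluster of disagreements at a time. The cost of flipping a cluster is exponential in its largest intersection with a column. So we need to show that these intersections are $O(\log L)$.

\subsection{Sparse families of blobs}

We work with collections of objects called \emph{blobs}. A blob $P$ has an integer size $s=s(P)\ge1$, an anchor in $G$, and a body $b(P)\subseteq G$. For a constant $C_0=C_0(d)$ we require that:
\begin{itemize}
\item the body lies within distance $C_0s$ of the anchor and has at most $C_0s$ sites in each column;
\item at most $C_0^s$ blobs have a given size $s$ and a given anchor.
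\end{itemize}
A random family of blobs is \emph{$\kappa$-sparse} if any distinct blobs $P_1,\dots,P_r$ all belong to it with probability at most $\exp(-\kappa\sum_is(P_i))$. We write $\cB$ for the union of the bodies of its members. By the Cauchy--Schwarz inequality, the disjoint union of two $\kappa$-sparse families is $\kappa/2$-sparse, however they are coupled. Here $C_0$ is replaced by $2C_0$.

\begin{lemma}\label{lem:clusters}
For a $\kappa$-sparse family with $\kappa$ sufficiently large, the following hold for all $t\ge1$.
\begin{enumerate}
\item[(a)] The probability that some component of $\cB$ has diameter at least $t$ is at most $L^de^{-c\kappa t}$.
\item[(b)] Let $R\subseteq G$ and $k\in[L]$. The probability that the components of $\cB$ within distance one of $R$ have, in total, at least $t$ sites in column $k$ is at most
\[
\exp\Big(\sum\nolimits_{(x,y)\in R}e^{-|x-k|}-c\kappa t\Big).
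\]
\end{enumerate}
\end{lemma}

The proof is at the end of this section. Next we define the line that will be moved. A bond of $[L]\times\Z_{2N}$ is \emph{planar} if its direction is $(1,0)$ or $(0,1)$, and \emph{vertical} in the second case. Link two broken planar bonds if they lie on a common unit square, and call the resulting classes \emph{planar components}. The \emph{flux} of a planar component in column $x$ is the sum of $(\sigma(x,y+1)-\sigma(x,y))/2$ over its vertical bonds in that column. Summing the increments of $\sigma$ around the squares that meet the component shows that the flux does not depend on $x$. Let $\Gamma(\sigma)$ be the union of the planar components of positive flux. Then $\Gamma(\tau\sigma)=\tau\Gamma(\sigma)$.

\begin{theorem}\label{thm:structure}
There is a constant $C_1=C_1(d)\ge1$ such that $\sigma\sim\mu$ can be coupled with a $c\beta$-sparse family of blobs with the following property. For each $4\le m\le L$, with probability at least $1-L^Ce^{-c\beta m}$ there are $h_1,\dots,h_L\in\Z_{2N}$ such that:
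\begin{enumerate}
\item[(i)] $\sigma(x,y)=g_{h_x}(y)$ at every site outside $\cB$;
\item[(ii)] $\Gamma(\sigma)$ is a single planar component, and $|y-h_x|\le C_1m$ whenever $(x',y)$ is a site of $\Gamma(\sigma)$ and $|x'-x|\le m$.
\end{enumerate}
\end{theorem}

We prove this in Section~\ref{sec:polymers}. For the rest of this section let $m=\lceil C_2\beta^{-1}\log L\rceil+4$. We choose $C_2$ so large that each error term of the form $L^Ce^{-c\beta m}$ below is at most $L^{-3d}$. Note that $e^{C\beta m}\le e^{C'\beta}L^{C'}$, and that $m$ is much smaller than $\ell$.

\begin{proof}[Proof of Lemma~\ref{lem:surface}]
Suppose that (i) and (ii) hold and that all components of $\cB$ have diameter less than $m$. This has probability at least $1-2L^{-3d}$. By (ii), $h_x$ varies by at most $C\ell\le N/10$ over the columns that meet $\Lambda_2$ or its boundary. The second coordinates of these sites lie in an interval of length at most $C\ell L^{d-2}\le N/10$.

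So for at least $3N/4$ of the $2N$ shifts of $\sigma$, every minus spin in $\Lambda_2$ or on its boundary lies in the shifted set $\cB$. These shifts belong to $\cA$: take for $U$ the union of $\Lambda_1$ and the minus clusters next to it. The claim follows from the shift invariance of $\mu$.
\end{proof}

\subsection{Swapping two configurations: Proof of Lemma~\ref{lem:phase}}

Let $\nu$ be $\mu$ or $\mu_U^\pm$, and let $X,Y$ be in its support. Let $D\subseteq G$ be the set of sites where they differ, and let $D^+\supseteq D$ be a set whose components have at most $w$ sites in each column. List the components of $D^+$ in a canonical order, and the sites of each component lexicographically, by column first. Exchange the spins of $X$ and $Y$ at the first $r$ sites of this list, and call the results $H_r$ and $H_r'$. Thus $(H_r)$ is a path from $X$ to $Y$.

The contribution of a bond to $B(H_r)+B(H_r')$ equals its contribution to $B(X)+B(Y)$, unless both of its endpoints are in $D$ and exactly one has been exchanged. Such a bond has an endpoint in the current column of the current component. There are at most $2dw$ of these, so
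\begin{equation}\label{eq:swap}
\nu(X)\nu(Y)\le e^{8d\beta w}\,\nu(H_r)\nu(H_r').
\end{equation}
The configurations $H_r$ and $H_r'$ differ exactly on $D$. Together with $r$ and $D^+$ they determine $(X,Y)$.

Now let $(X,Y)$ be random, and suppose that an event $\cE$ satisfies
\begin{equation}\label{eq:congestion}
\Pr[\cE^c]\le L^{-2d},\qquad \Pr[\cE,\ H_r=\eta]\le e^{C\beta}L^C\nu(\eta)\quad\text{for all $r$ and $\eta$}.
\end{equation}
The path has at most $L^d$ steps and never changes a fixed spin. If $\nu$ is comparable, summing Lemma~\ref{lem:compare} over the steps and the sites gives $\E|f(X)-f(Y)|\le\delta$.

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
Let $X,Y$ be independent samples from $\nu$. It suffices to verify~\eqref{eq:congestion}, and by symmetry we may do this for $\nu=\mu_U^+$.

Consider the Peierls contours of a sample from $\mu^+_{\Lambda_2}$. These are the classes of broken bonds, where two bonds are linked if they lie on a common unit square. Each contour is the edge boundary of a subset of $\Lambda_2$, which we take as its body. Its size is its number of bonds. The contours are blobs, and their bodies cover the minus spins. Flipping a body removes that contour and leaves the other broken bonds unchanged, so the family is $2\beta$-sparse.

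Since $\mu_U^+$ dominates $\mu^+_{\Lambda_2}$, the set $D$ can therefore be covered by the bodies of a $\beta$-sparse family. Let $\cE$ be the event that each component of $D$ has at most $m$ sites in each column. Lemma~\ref{lem:clusters}(b), applied to singletons $R$, gives $\Pr[\cE^c]\le L^{-3d}$. Take $D^+=D$. Then $(X,Y)\mapsto(H_r,H_r')$ is injective, and summing~\eqref{eq:swap} over $H_r'$ gives $\Pr[\cE,H_r=\eta]\le e^{8d\beta m}\nu(\eta)$.
\end{proof}

\subsection{Moving the line: Proof of Lemma~\ref{lem:shift}}

Two independent lines would be far apart. We therefore force the second line to be a translate of the first, and resample everything else.

\begin{proof}[Proof of Lemma~\ref{lem:shift}]
Let $\rho$ be the law of $\Gamma(\sigma)$ under $\mu$. Draw $\gamma\sim\rho$. Given $\gamma$, draw $X\sim\mu(\cdot\mid\Gamma=\gamma)$ and $Y\sim\mu(\cdot\mid\Gamma=\tau\gamma)$ independently. Both have law $\mu$, and each possible pair has probability $\mu(X)\mu(Y)/\rho(\gamma)$. We verify~\eqref{eq:congestion} in three steps.

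\medskip\noindent\emph{Step 1: the clusters are thin.}
Call $\gamma$ \emph{narrow} if it is a single planar component, and any two of its sites in columns at most $m$ apart have heights at most $2C_1m$ apart. For narrow $\gamma$, fix a site $(x,y_x)$ of $\gamma$ in each column. Let $A(\gamma)$ be the image in $G$ of
\[
\{(x,y):|y-y_x|\le3C_1m\}.
\]
This set is connected and contains every planar unit square that has a bond of $\gamma$ or $\tau\gamma$. Put $D^+=D\cup A(\gamma)$ and $w=(6C_1+2)m$. Call $(X,Y)$ \emph{good} if $\gamma$ is narrow and each component of $D^+$ has at most $w$ sites in each column.

Apply Theorem~\ref{thm:structure} to $X$ and to $Y$, and let $\cB$ be the union of the bodies of both families. When (i) and (ii) hold for both, $\gamma$ is narrow and the two values of $h_x$ are within $C_1m+1$ of $y_x$. Hence $D\subseteq A(\gamma)\cup\cB$. By Lemma~\ref{lem:clusters}(a) we may also assume that all components of $\cB$ have diameter less than $m$.

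A component of $\cB$ that meets column $k$ and is within distance one of $A(\gamma)$ is then within distance one of the rectangle
\[
R=[k-m,k+m]\times[y_k-5C_1m,\,y_k+5C_1m].
\]
For such a rectangle, $\sum_{(x,y)\in R}e^{-|x-k|}\le Cm$. Apply Lemma~\ref{lem:clusters}(b) with $t=m$ to all rectangles of this shape and to all singletons. A union bound shows that $(X,Y)$ is good with probability at least $1-CL^{-3d}$.

\medskip\noindent\emph{Step 2: a point of the path nearly determines $\gamma$.}
Let $\cH(\gamma)$ be the set of all configurations that occur as some $H_r$ for a good pair with line $\gamma$. Define $\cH'(\gamma)$ in the same way from the $H_r'$. If $\eta\in\cH(\gamma)$, there is a column $k$ such that, on $A(\gamma)$, the configuration $\eta$ agrees with $Y$ to the left of $k$ and with $X$ to the right of $k$.

Suppose we are given $\eta$, $k$, and the bonds of $\gamma$ that have an endpoint in column $k-1$, $k$ or $k+1$. Start from the vertical bonds of $\gamma$ in column $k+1$, and follow the broken planar bonds of $\eta$ through squares to the right of column $k$. These squares lie in $A(\gamma)$, so we find exactly the part of $\gamma$ to the right of $k$. In the same way we find the part of $\tau\gamma$ to the left of $k$. This recovers $\gamma$.

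Since $\gamma$ is narrow, the extra data take at most $M=2NL\cdot2^{Cm}$ values. So each $\eta$ lies in at most $M$ sets $\cH(\gamma)$. By the same argument, it lies in at most $M$ sets $\cH'(\gamma)$.

\medskip\noindent\emph{Step 3: congestion.}
Step 2 gives $\sum_\gamma\mu(\cH'(\gamma))\le M$. Call $\gamma$ \emph{light} if $\mu(\cH'(\gamma))\le ML^{3d}\rho(\gamma)$. The lines that are not light have total probability at most $L^{-3d}$. Let $\cE$ be the event that $(X,Y)$ is good and $\gamma$ is light. For fixed $\gamma$ and $r$, the map $(X,Y)\mapsto(H_r,H_r')$ is injective. By~\eqref{eq:swap},
\[
\Pr[\cE,\ H_r=\eta]\le e^{8d\beta w}\mu(\eta)\sum_{\substack{\gamma\text{ light}\\ \eta\in\cH(\gamma)}}\frac{\mu(\cH'(\gamma))}{\rho(\gamma)}\le e^{8d\beta w}M^2L^{3d}\mu(\eta).
\]
This proves~\eqref{eq:congestion}, so $\E|f(X)-f(Y)|\le\delta$.

\medskip
To finish, let $\varphi(\gamma)=\mu(f\mid\Gamma=\gamma)$. Jensen's inequality gives $\E|f(X)-\varphi(\tau\gamma)|\le\delta$ and $\E|\varphi(\gamma)-\varphi(\tau\gamma)|\le\delta$. Hence $\E|f(X)-\varphi(\gamma)|\le2\delta$, and by shift invariance $\E|f(\tau X)-\varphi(\tau\gamma)|\le2\delta$. The lemma follows from the triangle inequality.
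\end{proof}

It remains to prove Lemma~\ref{lem:clusters}. A large body can touch very many small ones. The point of part (b) is to count only the blobs needed to reach the given column.

\begin{proof}[Proof of Lemma~\ref{lem:clusters}]
A blob \emph{touches} a site if its body is within distance one of the site. Two blobs touch if their bodies are within distance one. Put $u(P)=e^{-\kappa s(P)/2}$. At most $C^s$ blobs of size $s$ touch a given site $z$. So for any constant $C'$ fixed in advance, and $\kappa$ large,
\begin{equation}\label{eq:sum}
\sum_{P\text{ touches }z}u(P)e^{C's(P)}\le1/C'.
\end{equation}

(a) A component of diameter at least $t$ yields a sequence of distinct members of the family, each touching the next, of total size at least $t/(3C_0)$. Such a sequence is present with probability at most $e^{-c\kappa t}\prod u(P)$. A body has at most $Cs^2$ sites. So by~\eqref{eq:sum}, the sum of $\prod u(P)$ over all sequences whose first blob touches a given site is at most one.

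(b) Let $r(P)$ be the distance from $b(P)$ to column $k$. Consider rooted trees of distinct blobs in which each child touches its parent and each leaf meets column $k$. Let $\Theta(P)$ be the sum of $\prod u$ over such trees with root $P$. We show that
\begin{equation}\label{eq:tree}
\Theta(P)\le u(P)e^{s(P)-r(P)},
\end{equation}
by induction on an upper bound for the depth of the trees. If $P'$ touches $(x,y)$, then $r(P')\ge|x-k|-3C_0s(P')$. So the inductive hypothesis and~\eqref{eq:sum} give
\begin{equation}\label{eq:site}
\sum_{P'\text{ touches }(x,y)}\Theta(P')\le\frac{e^{-|x-k|}}{4C_0}.
\end{equation}
The body of $P$ has at most $C_0s$ sites in each column, where $s=s(P)$. Hence the sum $a$ of $\Theta(P')$ over all $P'$ touching $P$ is at most $se^{-r(P)}$. If $r(P)=0$, then $\Theta(P)\le u(P)e^a\le u(P)e^s$. Otherwise $P$ must have a child, and by convexity $\Theta(P)\le u(P)(e^a-1)\le u(P)e^{s-r(P)}$. This proves~\eqref{eq:tree}.

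On the event in (b), take a spanning forest of the members of the family connected to $R$, with roots touching $R$. Prune it until every leaf meets column $k$. The remaining forest has total size at least $t/C_0$. By~\eqref{eq:site} the probability of the event is at most
\[
e^{-\kappa t/(2C_0)}\prod_{P\text{ touches }R}(1+\Theta(P))\le\exp\Big(\sum\nolimits_{(x,y)\in R}e^{-|x-k|}-\frac{\kappa t}{2C_0}\Big).\qedhere
\]
\end{proof}

\section{Polymer models for the interface}\label{sec:polymers}

In this section we prove Theorem~\ref{thm:structure}. There are $d$ levels, numbered $0,\dots,d-1$. For $d=3$ the polymers at the three levels are bubbles in the bulk, walls on the interface, and irregular pieces of the step. Summing over the polymers of one level changes the weight of what remains. We record this change by attaching random sets, called decorations, which restores an exact product structure at the next level.

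\subsection{States and polymers}

For $0\le j\le d-1$ let $N_j=L^{d-1-j}$ and $G_j=[L]\times\Z_{N_j}$. Like $G=G_0$, this is a quotient of a slab, now of dimension $d-j$, and we define distances in the same way. Reduction of the second coordinate gives projections $\pi_j:G\to G_j$ and $G_i\to G_j$ for $i\le j$. They do not increase distances. We say that a point lies \emph{above} its projections. A connected set is \emph{small} if its diameter is at most $L/10$.

The \emph{fiber} of $v\in G_j$ is $F(v)=\pi_j^{-1}(v)$. For $j\ge1$ it is a cycle of bonds of direction $(0,N_j)$, and an odd number of these are broken. It is \emph{flat} if exactly one is broken. Fibers of level $0$ are single sites and are always flat. A bond is \emph{$j$-lateral} if its direction is $(1,0)$, or $(0,L^i)$ with $L^i<N_j$. Every other bond belongs to the cycle of exactly one fiber of level at most $j$. All fibers contained in a flat fiber are flat.

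Translations by multiples of $N_j$, which we call \emph{$j$-shifts}, act simply transitively on the $2L^j$ flat spin patterns on $F(v)$. Inside a box of $G_j$ we identify the fibers with each other by lateral translations. Each flat fiber then has a \emph{height} in $\Z_{2L^j}$. Flat fibers above nearest neighbors have the same height exactly when no bond between them is broken. At level $0$ the height is just the spin.

A \emph{$j$-state} is a configuration $\sigma$ together with, for each $i<j$, a set of connected subsets of $G_i$, called \emph{$i$-decorations}. A vertex $v\in G_j$ is \emph{marked} if at least one of the following holds:
\begin{itemize}
\item $F(v)$ is not flat;
\item $F(v)$ contains an endpoint of a broken $j$-lateral bond;
\item some decoration has a vertex above $v$.
\end{itemize}
Let $R_j=10^{j+1}$, and let $K_j\subseteq G_j$ be the set of vertices within distance $R_j$ of a mark. A vertex is \emph{quiet} if there is no mark within distance $R_j/2$. Vertices outside $K_j$ are quiet, and so are their neighbors. Adjacent quiet vertices have the same height.

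Forgetting decorations turns a $j$-state into an $i$-state, so $K_i$ is defined for all $i\le j$. A $j$-state is \emph{admissible} if, for every $i<j$, the set $K_i$ has no small component and every $i$-decoration meets $K_i$. We also define
\[
S_i=\{z\in G:\pi_k(z)\in K_k\text{ for all }k\le i\},\qquad S_{-1}=G,
\]
and call $S_{j-1}\cap F(v)$ the \emph{core} of $v\in G_j$. The core is never empty, since for $j\ge1$ it contains the endpoints of the broken bonds of the cycle $F(v)$.

We need one topological fact. Let $j\le d-2$, and let $P\subseteq G_j$ be small and connected. One component of $G_j\setminus P$, the \emph{exterior}, contains everything outside the bounding box of $P$. The others are the \emph{holes} of $P$. For each component $W$ of $G_j\setminus P$, the vertices of $P$ adjacent to $W$ form a connected set. This follows from~\cite[Lemma 2]{Timar}, applied in a slightly larger box, because triangles generate the cycle space of our adjacency graph on a box. In particular, if $P$ is a component of $K_j$, then all these vertices have the same height $h_W$.

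\begin{lemma}\label{lem:quiet}
Let $j\ge1$, and let $v\in G_j$ be quiet in a $j$-state, which need not be admissible.
\begin{enumerate}
\item[(a)] The core of $v$ is connected and has at most $C$ sites. Its union with the core of any adjacent quiet vertex is connected.
\item[(b)] For $i<j$, no small component of $K_i$ has a vertex above $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Above the ball of radius $R_j/2$ about $v$ there are no decorations, and $\sigma$ agrees with some $g_h$. To see the latter, choose $h$ so that $g_h$ has no mark in this ball, and then adjust $h$ by a multiple of $N_j$. By translating we may take $h=0$. For $i<j$, the marks of $g_0$ in $G_i$ are the vertices with $y\in[-N_{i+1},N_{i+1})$. So above $v$ the set $K_i$ is given by $y\in[-A_i,A_i)$ modulo $N_i$, where $2N_{i+1}\le A_i\le CN_{i+1}$.

(a) Write the sites of $F(v)$ as $y=y_0+\sum_{i<j}a_iN_{i+1}$, with $0\le y_0<N_j$ fixed and $-L/2<a_i\le L/2$. Given $a_{i+1},\dots,a_{j-1}$, membership in $K_i$ restricts $a_i$ to an interval of bounded length that contains $0$. So the core has bounded size. Each of its sites is joined to $y_0$ inside the core by moving $a_0$ to $0$, then $a_1$, and so on. The site $y_0$ is the upper endpoint of the broken bond of $F(v)$. For adjacent vertices of the same height these endpoints are adjacent.

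(b) Let $i\le j-2$. A vertex of $K_i$ above $v$ is within distance $R_i$ of a mark of level $i$, which lies above some $v'$ near $v$. The marks of level $i$ above $v'$ form a path of $2N_{i+1}/N_j\ge2L$ vertices in direction $(0,N_j)$. This path is not small.

Now let $i=j-1$. The vertices of $G_i$ above $v$ form a cycle of length $L$, which meets $K_i$ in one short arc. Suppose that this arc lies in a small component of $K_i$. The rest of the cycle lies in the exterior of that component, so the two ends of the arc have the same height. But all fibers along the arc are flat, and exactly one consecutive pair of them is joined by a broken bond. So the two heights differ, a contradiction.
\end{proof}

By part (b), a small component of $K_i$ with $i<j$ lies above vertices that are not quiet, and hence well inside one component of $K_j$. Each decoration also lies above marks of one component. Therefore \emph{admissibility is a separate condition on the spins and decorations above each component of $K_j$}, and this condition is invariant under $j$-shifts.

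A \emph{placed polymer} of level $j$ is a component $P$ of $K_j$ in an admissible $j$-state, together with the spins and decorations above it. For $j\le d-2$ we require $P$ to be small. A \emph{polymer} is a placed polymer modulo $j$-shifts. We use the same letter for a polymer and its support in $G_j$. Two polymers are \emph{compatible} if their supports are at distance at least two.

\begin{lemma}\label{lem:bijection}
For $j\le d-2$, the admissible $j$-states are in bijection with the pairs consisting of
\begin{itemize}
\item a \emph{skeleton}, that is, an admissible $j$-state $\xi$ in which $K_j$ has no small component, and
\item a set of pairwise compatible polymers at distance at least two from $K_j(\xi)$.
\end{itemize}
A state agrees with its skeleton above the components of $K_j$ that are not small.

For $j=d-1$, each set of pairwise compatible polymers arises from exactly $2N$ admissible states, except that a polymer with support $[L]$ arises from at most $2N$.
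\end{lemma}

\begin{proof}
Let $j\le d-2$, and let $P$ be a small component of $K_j$ with exterior height $h$. To \emph{erase} $P$, replace everything above $P$ by flat undecorated fibers of height $h$, and shift everything above each hole $W$ by $h-h_W$. This removes the marks in $P$ and creates no others. The other components are at most shifted, and those that are not small are not moved.

Conversely, suppose that $P$ is at distance at least two from $K_j$. Then the height is constant on $P$. We \emph{insert} $P$ with this exterior height and shift the contents of its holes to match. The two operations are inverse to each other and preserve admissibility. Erasing all small components in a fixed order, innermost first, gives the bijection.

For $j=d-1$ the supports are intervals of $[L]$. Given the height at one vertex outside them, there is exactly one way to place the polymers so that consecutive heights match.
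\end{proof}

\subsection{Counting polymers}

The \emph{excess} $e(P)$ of a polymer of level $j$ is the number of broken $j$-lateral bonds above $P$, plus the sum, over all fibers of levels $1,\dots,j$ above $P$, of the number of broken bonds of the cycle minus one. Up to an additive constant, $B(\sigma)$ is the sum of the excesses of the components of $K_j$. The \emph{size} $s(P)$ is $e(P)$ plus the total cardinality of the decorations above $P$.

For a placed polymer let $T(P)=S_j\cap\pi_j^{-1}(P)$ be the union of the cores of its vertices. Put $t_i=4^{-i}L/20$. A \emph{root} of $P$ is a site $z\in T(P)$ such that every component of $T(P)$ not containing $z$ has diameter greater than $t_{d-1}$.

\begin{lemma}\label{lem:count}
Every placed polymer $P$ has a root and satisfies $|P|\le|T(P)|\le Cs(P)$. At most $C^s$ placed polymers of size $s$ have a given root.
\end{lemma}

\begin{proof}
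Define $T_j=P$ and, for $i<j$, let $T_i$ be the set of vertices of $K_i$ above $T_{i+1}$. Then $T_0=T(P)$, and $T_i=\pi_i(T_0)$ because cores are nonempty.

\medskip\noindent\emph{Size.}
Consider the following items above $P$: broken $j$-lateral bonds, broken bonds in the cycles of non-flat fibers of level at most $j$, and vertices of decorations. There are at most $2s$ items. They account for all marks in $P$, so $|P|\le Cs$. At a level $i<j$ they account for at most $4s$ marks. Any other mark of level $i$ near $T_i$ comes from the unique broken bond of a flat fiber of level $i+1,\dots,j$. There are at most $2d$ such marks above each vertex of $G_{i+1}$. Hence $|T_i|\le C(|T_{i+1}|+s)$, and so $|T_0|\le Cs$.

\medskip\noindent\emph{Existence of a root.}
Take an admissible state that contains $P$. If $j\le d-2$, erase all other small components of $K_j$; this at most shifts $P$. We show by induction that, for $i<j$, every component of $S_i$ has diameter greater than $t_i$. For $i=0$ this is part of admissibility.

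Let $1\le i\le\min\{j,d-2\}$, and let $Q$ be a component of $S_i$ of diameter at most $t_i$. If $i=j$, assume that $Q$ lies above $P$. Let $E$ be the set of adjacent pairs $\{v,v'\}$ with $v\in\pi_i(Q)$ and $v'\notin K_i$. For such a pair $v$ is quiet, so by Lemma~\ref{lem:quiet}(a) the set $Q$ contains the core of $v$ and of every adjacent quiet vertex of $K_i$. It follows that each triangle has zero or two edges in $E$. Since triangles generate the cycle space of a box, $E$ is the edge boundary of a set $Z$ within distance one of the bounding box of $\pi_i(Q)$. No edge of $E$ lies inside $K_i$, so each component of $K_i$ is contained in $Z$ or disjoint from it.

Suppose first that $\pi_i(Q)$ is disjoint from $Z$. A component of $K_i$ inside $Z$ would be small and would not contain $\pi_i(Q)$, and there is no such component. So every vertex of $Z$ is quiet. The union of $Q$ and the cores of the vertices of $Z$ is then closed under adjacency in $S_{i-1}$. By Lemma~\ref{lem:quiet}(a) its diameter is at most $3t_i+C\le t_{i-1}$. This contradicts the inductive hypothesis.

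Hence $\pi_i(Q)\subseteq Z$, and the component of $K_i$ containing $\pi_i(Q)$ is small. For $i<j$ this contradicts admissibility and completes the induction. For $i=j$ we get $P\subseteq Z$. An edge leaving $Z$ at a vertex with the largest last coordinate shows that $\pi_j(Q)$ contains a vertex of $P$ adjacent to the exterior. The cores of all such vertices form one connected set, so there is at most one such $Q$. Thus $P$ has a root when $1\le j\le d-2$.

For $j=0$ the set $T(P)=P$ is connected. For $j=d-1$, call an endpoint of the interval $P$ an \emph{inner end} if it has a neighbor outside $P$. A component of $T(P)$ that avoids the inner ends is a component of $S_{d-2}$, so its diameter exceeds $t_{d-2}$. It remains to connect the cores of the inner ends when there are two. Each of these columns has exactly one broken vertical bond in $G$. By parity, the two bonds are linked by broken planar bonds above $P$. Planar bonds are lateral at all levels below $d-1$, so their endpoints lie in $T(P)$.

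\medskip\noindent\emph{Counting.}
At most $|T_0|/t_{d-1}$ components of $T_0$ avoid the root. Choosing one site in each costs a factor of at most $L^{d|T_0|/t_{d-1}}\le2^{|T_0|}$. So there are at most $C^s$ choices for $T_0$, and for the broken bonds that meet it.

These determine the status of every bond that meets $\pi_i^{-1}(T_i)$, by induction on $i$. Indeed, let $v\in T_{i+1}$, and consider the cycle in $G_i$ above $v$. At least one of its vertices lies in $T_i$. A vertex of the cycle outside $T_i$ is unmarked. So no broken $i$-lateral bond meets its fiber, and that fiber is a translate of its neighbors on the cycle.

The spins above $P$ are now determined up to at most $2^{|P|}$ signs. Finally, each $i$-decoration above $P$ meets $K_i$, and it does so in a vertex of $T_i$. There are at most $C^{s+|T_i|}$ families of connected sets that meet $T_i$ and have total cardinality at most $s$.
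\end{proof}

The $j$-shifts act transitively on each fiber. So Lemma~\ref{lem:count} also shows that at most $C^s$ polymers of size $s$ contain a given vertex of $G_j$.

\subsection{Polymer weights}

We use the following form of the theorem of Koteck\'y and Preiss~\cite{KP}. Write $P^+$ for the set of vertices within distance one of $P$. Suppose that polymer weights $w(P)\ge0$ and a number $\kappa\ge0$ satisfy
\begin{equation}\label{eq:KP}
\sum_{P:\,v\in P^+}w(P)e^{(1+\kappa)|P^+|}\le1\qquad\text{for all }v\in G_j.
\end{equation}
Let $\Xi(K)$ be the sum of $\prod w(P)$ over the sets of pairwise compatible polymers with $P^+\cap K=\emptyset$. Then
\begin{equation}\label{eq:expansion}
\log\Xi(K)=\sum_{J:\,J\cap K=\emptyset}\Phi(J),\qquad|\Phi(J)|\le e^{-\kappa|J|},
\end{equation}
where $J$ ranges over connected sets. The number $\Phi(J)$ is the total contribution of the clusters whose sets $P^+$ have union $J$. It does not depend on $K$, and it has the symmetries of the weights.

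\begin{lemma}\label{lem:weights}
There are random admissible $j$-states $\xi_j$, $0\le j\le d-1$, with the following properties. The state $\xi_0$ has law $\mu$, and $\xi_{j+1}$ is the skeleton of $\xi_j$ with some $j$-decorations added. Conditionally on $\xi_{j+1},\dots,\xi_{d-1}$, any distinct polymers $P_1,\dots,P_r$ of level $j$ all occur in $\xi_j$ with probability at most $\exp(-c\beta\sum_is(P_i))$.
\end{lemma}

\begin{proof}
We construct $\xi_j$ by induction, so that its law on admissible $j$-states is proportional to
\begin{equation}\label{eq:W}
W_j(\xi)=\exp\Big(-2\beta B(\sigma)+\sum_{v\in G_j}a_j(v)\Big)\prod_{i<j}\ \prod_{J\text{ an $i$-decoration}}\psi_i(J,J\cap K_i).
\end{equation}
The functions $a_j$ and $\psi_i$ are invariant under translating all their arguments by $\tau$, and satisfy:
\begin{itemize}
\item $a_j(v)$ depends only on the state above the ball of radius $R_j/2$ about $v$, vanishes if $v$ is quiet, and is at most $C|S_{j-1}\cap F(v)|$ in absolute value;
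\item $0\le\psi_i(J,\cdot)\le e^{-c\beta|J|}$.
\end{itemize}
For $j=0$ this holds with $a_0=0$.

Suppose it holds for $j$. Up to a constant, \eqref{eq:W} is a product over the components $P$ of $K_j$ of the factors
\[
w(P)=\exp\Big(-2\beta e(P)+\sum_{v\in P}a_j(v)\Big)\prod_{i<j}\ \prod_{J\text{ above }P}\psi_i(J,J\cap K_i).
\]
Each factor depends only on the state above $P$, modulo $j$-shifts. For a polymer, Lemma~\ref{lem:count} gives $\sum_{v\in P}|a_j(v)|\le C|T(P)|\le Cs(P)$. Hence $w(P)\le e^{-c\beta s(P)}$.

Let $j\le d-2$. By Lemma~\ref{lem:bijection}, given the skeleton, each allowed set of polymers has probability proportional to $\prod w(P)$. Deleting $P_1,\dots,P_r$ from such a set shows that they all occur with probability at most $\prod_iw(P_i)$. The same bound holds for $j=d-1$, with no conditioning. The later states will be generated from the skeleton using fresh randomness, so this is the bound in the statement.

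It remains to construct $\xi_{j+1}$ for $j\le d-2$. A skeleton $\xi$ has probability proportional to $W_j(\xi)\,\Xi(K)$, where $K=K_j(\xi)$. By Lemma~\ref{lem:count} and the bound on $w$, condition~\eqref{eq:KP} holds with $\kappa=c\beta$. For $v\in G_j$ and connected $J$ meeting $K$, put
\[
q(v)=\sum_{J\ni v}e^{-\kappa|J|}\le1,\qquad
\psi_j(J,J\cap K)=\exp\big(|J\cap K|e^{-\kappa|J|}-\Phi(J)\big)-1 .
\]
Then $0\le\psi_j\le e^{-\kappa|J|/2}$, and~\eqref{eq:expansion} gives
\[
\frac{\Xi(K)}{\Xi(\emptyset)}=\prod_{v\in K}e^{-q(v)}\prod_{J:\,J\cap K\ne\emptyset}\big(1+\psi_j(J,J\cap K)\big).
\]
Given the skeleton, add each $J$ that meets $K$ as a $j$-decoration, independently, with probability $\psi_j/(1+\psi_j)$. The result $\xi_{j+1}$ has a law of the form~\eqref{eq:W}, with
\[
a_{j+1}(v)=\sum_{v'\in K_j\text{ above }v}\big(a_j(v')-q(v')\big)-a^0(v).
\]
Here $a^0(v)$ is the value of the sum when $v$ is quiet. This value is well defined. Indeed, the sum depends only on the state above the ball of radius $R_j+1$ about $v$, and for quiet $v$ the possible states there are $(j+1)$-shifts of each other. The sum is at most $C|S_j\cap F(v)|$ in absolute value, and $|a^0(v)|\le C$ by Lemma~\ref{lem:quiet}(a). Since cores are nonempty, $a_{j+1}$ has the required properties.
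\end{proof}

\subsection{From polymers to blobs: Proof of Theorem~\ref{thm:structure}}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $\sigma_j$ be the spin configuration of $\xi_j$. The blobs are the placed polymers of all levels whose size is at most $c_0L$, where $c_0=c_0(d)$ is sufficiently small. The anchor of a blob is one of its roots. By Lemma~\ref{lem:count}, the set $T(P)$ of a blob is connected. The random family consists of the blobs that occur in $\xi_0,\dots,\xi_{d-1}$. Applying Lemma~\ref{lem:weights} one level at a time shows that it is $c\beta$-sparse. The probability that a polymer of size greater than $c_0L$ occurs is at most $L^Ce^{-c\beta L}$, and we assume that none does.

\medskip\noindent\emph{Bodies.}
Let $P$ have level $j\le d-2$. Fill each hole $W$ with flat fibers of height $h_W$. The body of $P$ is the set of sites above $P$ and its holes where the result differs from the flat state at the exterior height. If $P$ has level $d-1$, choose an inner end, whose column equals $g_h$ for some $h=h(P)$. The body of $P$ is then the set of sites above $P$ where the spins differ from $g_h$.

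In both cases, start at a site of the body and move in direction $\pm(1,0)$ until reaching the exterior or the chosen end. One of the two directions does so within $Cs(P)$ steps. On the way we cross a broken bond of $P$, whose endpoints lie in $T(P)$. Different sites of one column give different bonds. So the body has at most $s(P)$ sites in each column and lies within distance $Cs(P)$ of the anchor, as required.

\medskip\noindent\emph{Property (i).}
Erasing an innermost polymer changes the spins exactly on its body and moves no other polymer. Hence $\sigma=\sigma_0$ agrees with $\sigma_{d-1}$ outside the bodies of levels below $d-1$. Put $h_x=h(P)$ if $x$ lies in a polymer $P$ of level $d-1$. Otherwise, let $h_x$ be such that column $x$ of $\sigma_{d-1}$ equals $g_{h_x}$. Then (i) holds.

\medskip\noindent\emph{Property (ii).}
A planar component of nonzero flux meets every column. For $j\le d-2$ its bonds are $j$-lateral, so it lies above a component of $K_j$ that is not small. By Lemma~\ref{lem:bijection}, $\Gamma(\sigma)=\Gamma(\sigma_{d-1})$.

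In $[L]\times\Z_{2N}$, an unmarked column of $\sigma_{d-1}$ has two broken vertical bonds, at distance $N$ from each other. One contributes flux $+1$ and the other $-1$. Above a polymer $P$ of level $d-1$ there are at most $Cs(P)<N/2$ broken planar bonds. So, within the columns of $P$, the planar component of the positive bond at an inner end avoids the negative bond of that column. It therefore has flux one. If $P$ has a second inner end, this component contains the positive bond there and not the negative one.

These pieces, together with the positive bonds of the columns outside $K_{d-1}$, form one planar component. It is the only one of positive flux, so it equals $\Gamma(\sigma)$. Its height varies by at most $Cs(P)$ above each polymer $P$ and is constant between polymers.

So (ii) holds if, for each $x$, the total size $\Sigma_x$ of the polymers of level $d-1$ that meet $[x-m,x+m]$ is at most $m$. Let $\kappa=c\beta$ be the rate in Lemma~\ref{lem:weights}. Summing over the possible sets of such polymers gives
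\[
\Pr[\Sigma_x>m]\le e^{-\kappa m/2}\prod_{P\text{ meets }[x-m,x+m]}\big(1+e^{-\kappa s(P)/2}\big)\le e^{-\kappa m/2+2m+1}.
\]
A union bound over $x$ completes the proof.
\end{proof}

\section{Applications to perfect sampling and to the plus phase}

We now prove the two corollaries. Both use the fact that the laws at time $t$ from any two initial states are within total variation distance $2^{-\lfloor t/\tmix\rfloor}$.

\begin{proof}[Proof of Corollary~\ref{cor:cftp}]
Run the chains from all plus and all minus under the monotone coupling. The probability that they differ at a given site at time $t$ is the difference of their marginals there. So they have not coalesced with probability at most $n2^{-\lfloor t/\tmix\rfloor}$. With the usual doubling of the starting time, coupling from the past simulates $O(\tmix\log(2n))$ units of time in expectation. Updates occur at total rate $n$, and the result follows from Theorem~\ref{thm:main}.
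\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:decay}]
Let $u=P_t\sigma_0$ and $m_\beta=\mu^+(\sigma_0)$. We have $|u|\le1$, $u\le u(+)$ and $\mu^+(u)=m_\beta$. Hence
\[
\operatorname{Var}_{\mu^+}(u)\le2\mu^+(|u-m_\beta|)\le4\big(u(+)-m_\beta\big).
\]
Let $\Lambda=[-r,r]^d$. Fixing the spins outside $\Lambda$ to plus can only increase $u(+)$. Peierls' argument gives $\mu_\Lambda^+(\sigma_0)-m_\beta\le Ce^{-r}$ for large $\beta$. By Theorem~\ref{thm:main},
\[
u(+)-m_\beta\le Ce^{-r}+C\exp\big(-te^{-C\beta}r^{-C}\big).
\]
Take $r=\lceil t^{1/(C+1)}\rceil$ and any $\alpha<1/(C+1)$.
\end{proof}

\end{document}
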